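\documentclass[leqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\de}{\mathrm{d}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fin}{\mathrm{fin}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sn}{sn}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{claim}[theorem]{\indent\sc Claim}
\newtheorem{example}[theorem]{\indent\sc Example}
\numberwithin{equation}{section}

\title[Hilbert's Tenth Problem and finite order]{Hilbert's Tenth Problem -- entire and meromorphic functions of finite order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
\noindent Pasten has shown that Hilbert's Tenth Problem is unsolvable for the entire functions of order at most a fixed $\rho$. We settle the problem for the ring of all entire functions of finite order and for the field of all meromorphic functions of finite order, with coefficients in $\Z[z]$ and no additional predicates. More generally, the integers are Diophantine in every ring of entire functions containing $\Q[z]$ whose growth is bounded by a fixed tower of exponentials. The proofs iterate an argument used by Mantova and Masser to solve polynomial-exponential equations.
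\end{abstract}

\maketitle

\section{Introduction}\label{intro}

In \cite{Pas} Pasten gave a negative solution of Hilbert's Tenth Problem for certain rings of entire functions. For a ring $R$ of functions of a complex variable $z$, the problem asks for an algorithm deciding whether a finite system of polynomial equations with coefficients in $\Z[z]$ has a solution in $R$. We say that such a system \emph{defines} the set of values taken by one distinguished unknown on its solutions in $R$, and we call that set \emph{Diophantine}. If $\Z$ is Diophantine in $R$ then there is no algorithm, by the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{DPR,Mat}.

The case of all entire functions is a well-known open problem (see \cite{PZ,CGPPV}), and it has been approached through subrings. Denef \cite{Den} treated the polynomials. Chompitaki, Garcia-Fritz, Pasten, Pheidas and Vidaux \cite{CGPPV} treated the exponential polynomials of finite order. Garcia-Fritz and Pasten \cite{GP2} treated rings of functions of finite order whose only holonomic elements are the polynomials, for example rings of lacunary functions. Finally \cite{Pas} deals with the ring of functions of order at most $\rho$, for each fixed $\rho$. All of these are proper subrings of the ring $\cH_\fin$ of entire functions of finite order, and as far as we know the problem for $\cH_\fin$ itself has remained open.

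Less is known for fields. Vidaux \cite{Vid} treated non-archimedean meromorphic functions, and Pheidas and Vidaux \cite{PV} treated complex meromorphic functions of at least two variables. Both results allow side conditions on the value of an unknown at a point. We know of no published result for a field of functions meromorphic on $\C$ that contains $\C(z)$.

We shall settle the problem for $\cH_\fin$ and for the field $\cM_\fin$ of meromorphic functions of finite order, and we can go a long way beyond finite order. Put $\exp_0(r)=r$ and $\exp_{k+1}(r)=\exp(\exp_k(r))$. Let $\cM_k$ be the field of functions $x$ meromorphic on $\C$ whose Nevanlinna characteristic satisfies
\[ T(r,x)=O(\exp_k(r)), \]
and let $\cH_k$ be the ring of entire functions in $\cM_k$. Thus $\cM_\fin\subset\cM_1$, and $\cH_k$ contains every entire $x$ with $|x(z)|\le\exp_{k+1}(|z|)$ for large $|z|$.

\begin{theorem}\label{thm1}
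For each $k\ge0$ there is a system of equations over $\Z[z]$ which defines $\Z$ in every ring $R$ with $\Q[z]\subseteq R\subseteq\cH_k$. Hence Hilbert's Tenth Problem is unsolvable for all these rings, and in particular for $\cH_\fin$.
\end{theorem}

No closure property is demanded of $R$, so the case $k=1$ covers all the rings of entire functions of finite order mentioned above, with a single system.

Our result for fields is the following.

\begin{theorem}\label{thm2}
For each $k\ge1$ there is a system of equations over $\Z[z]$ which defines $\Z$ in every field $R$ with $\cM_\fin\subseteq R\subseteq\cM_k$. Hence Hilbert's Tenth Problem is unsolvable for all these fields, and in particular for $\cM_\fin$.
\end{theorem}

\subsection*{A proof sketch}
The starting point is the method by which Mantova and Masser \cite{MM} solve equations such as $e^z+e^{1/z}=1$. Suppose that $\Phi$ is analytic without zeroes on an affine curve, and of finite order at the punctures. By matching periods and then applying the Borel--Carath\'eodory inequality, their argument shows that $\de\Phi/\Phi$ is a \emph{rational} differential. They play this off against a theorem of Ax. We play it off against the fact that a non-zero rational differential has only finitely many zeroes.

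Here is the simplest instance. Let $\Phi,\Psi$ be units of $\cH_\fin$, with $\Phi$ non-constant, and let $c$ be a constant with
\begin{equation}\label{toy}
\Psi-1\equiv c(\Phi-1)\mod(\Phi-1)^2 .
\end{equation}
Then $\Phi=e^\phi$ and $\Psi=e^\psi$ for polynomials $\phi,\psi$. The rational differential $\de\Psi/\Psi-c\,\de\Phi/\Phi$ vanishes at the infinitely many zeroes of $\Phi-1$, so $\psi-c\phi$ is constant. At points where $\phi=0$ or $\phi=2\pi i$ the value of $\psi$ lies in $2\pi i\Z$, and so $c$ is an integer. Conversely every integer occurs, with $\Psi=\Phi^c$.

This argument has three limitations. A subring need not have non-constant units. In infinite order the differentials are no longer rational. And in a field the congruence \eqref{toy} says nothing.

For the first, we replace units by solutions of $f(x)=f(z)y^2$ for a quartic $f$. These are maps from a double cover of the $z$-plane to an elliptic curve, and $\de x/\sqrt{f(x)}$ takes the place of $\de\Phi/\Phi$. The use of such twisted curves, and the recovery of an integer from the behaviour of a rational solution at one point, are due to Denef \cite{Den}. The familiar obstacle is the abundance of transcendental solutions.

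We meet this obstacle, and the second limitation too, by \emph{repeating} the congruence. Starting from $x_0=z$ we ask for solutions $x_1,x_2,\ldots$ such that $x_{j+1}/x_j$ equals $c$ at the simple zeroes of $x_j$. If $c$ is an odd integer there is such a chain of rational functions. If $c$ is not an integer, then $x_1$ is transcendental. Moreover the differential attached to $x_{j+1}$, which is one exponential smaller than $x_{j+1}$, must be large enough to account for all the simple zeroes of $x_j$. So each link costs an exponential, and a long chain cannot stay in $\cM_k$.

For the third limitation, we express the vanishing of one function at the simple zeroes of another by the existence of a point on a curve of genus one. That point then has to be constructed with finite order. Much as with the period correction in \cite{MM}, we do this by removing the monodromy of an algebraic solution with an integral of polynomial growth. Defining a valuation by a local obstruction together with a local-global principle is an idea of Julia Robinson \cite{Rob}, and gluing sections by translations along the fibres comes from Kodaira's theory of elliptic surfaces \cite{Kod}.

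\subsection*{Further remarks}
Each of our systems can be replaced by one equation, because $a^2=zb^2$ forces $a=b=0$ for meromorphic $a,b$.

We do not settle the problem for the ring of all entire functions. The length of our chain depends on $k$, and Example~\ref{ex} shows that without a growth condition there are chains for every $c\ne0$. Nor does Theorem~\ref{thm2} apply to $\C(z)$ or to the meromorphic functions of order at most $\rho$, since we have no uniform bound for the orders of the auxiliary points.

\subsection*{Structure of the paper}
Section~\ref{prelim} collects the classical results that we use. In Section~\ref{growth} we prove the main lemma on chains, and in Section~\ref{proof1} we deduce Theorem~\ref{thm1}. The curves of genus one are studied in Section~\ref{genus}, and Theorem~\ref{thm2} is proved in Section~\ref{proof2}. Section~\ref{examples} contains examples.

\section{Preliminaries}\label{prelim}

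We use the standard notation $m,N,T$ of Nevanlinna theory. An estimate holds \emph{nearly everywhere} if it holds for all large $r$ outside a set of finite Lebesgue measure.

\begin{lemma}\label{nev}
Let $x$ be a non-constant function meromorphic on $\C$. Then $T(r,x)\to\infty$, and:
\begin{enumerate}
\item[(a)] $m(r,1/x)+N(r,1/x)=T(r,x)+O(1)$;
\item[(b)] $m(r,x'/x)=O(\log r+\log T(r,x))$ nearly everywhere;
\item[(c)] if $T(r,x)=O(\log r)$ nearly everywhere, then $x$ is rational;
\item[(d)] if the spherical derivative $|x'|/(1+|x|^2)$ is bounded by a power of $|z|$ for large $|z|$, then $x$ has finite order.
\end{enumerate}
\end{lemma}

\begin{proof}
See \cite[Chapters 1 and 2]{Hay}. Part (b) is the lemma on the logarithmic derivative, which serves here as Borel--Carath\'eodory does in \cite{MM}. Part (d) is immediate from the Ahlfors--Shimizu form of $T$.
\end{proof}

Next is Bloch's Theorem.

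\begin{lemma}\label{bloch}
There is an absolute constant $b>0$ with the following property. If $g$ is analytic on a disc with centre $\zeta$ and radius $\varrho$, and $g'(\zeta)\neq0$, then $g$ maps some subdomain univalently onto a disc of radius $b\varrho|g'(\zeta)|$.
\end{lemma}

\begin{proof}
See \cite[Chapter XII]{Con}.
\end{proof}

For the rest of the paper we fix
\[ f(X)=(1-X^2)(1-4X^2),\qquad S(w)=\tfrac12\sn(2w), \]
where $\sn$ is Jacobi's function with modulus $\frac12$ and complete integrals $K,K'$. We recall the following from \cite[Chapter XXII]{WW}. The function $S$ is odd, with
\[ S'^2=f(S),\qquad S'(0)=1,\qquad S(w+K)=-S(w). \]
Its period lattice is $\Omega=2K\Z+iK'\Z$, and it has degree two on $\C/\Omega$. Its zeroes form the lattice $\Lambda=K\Z+iK'\Z$, its poles form the coset $\frac12iK'+\Lambda$, and all of them are simple.

\begin{lemma}\label{mult}
\textup{(a)} If $a\in\C$ satisfies $a\Lambda\subseteq\Lambda$ or $a\Omega\subseteq\Omega$, then $a\in\Z$.

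\textup{(b)} For each odd integer $n$ there is $\mu_n$ in $\Q(X)$ with $S(nw)=\mu_n(S(w))$. We have $\mu_{nn'}=\mu_n\circ\mu_{n'}$ and
\begin{equation}\label{mu}
f(\mu_n(X))=f(X)\,(\mu_n'(X)/n)^2 .
\end{equation}
Further $\mu_n(X)/X$ takes the value $n$ at $0$ and a value $\pm1/n$ at $\infty$.
\end{lemma}

\begin{proof}
The lattice $\Lambda$ has Legendre invariant $\frac14$, so its $j$-invariant is $2^413^3/3^2$. This is not an algebraic integer, so $\Lambda$ has no complex multiplication \cite[II.6.1]{Sil}. Neither has its sublattice $\Omega$, and (a) follows.

For odd $n$ the function $S(nw)$ is invariant under $\Omega$ and under $w\mapsto K-w$, so it is a rational function $\mu_n$ of $S(w)$. The Taylor series $S(nS^{-1}(X))=nX+\cdots$ has rational coefficients, so $\mu_n\in\Q(X)$. The composition rule is clear, and differentiation gives \eqref{mu}. At a pole of $S(w)$ the function $S(nw)$ also has a simple pole. So $\mu_n(X)\sim\gamma X$ at $\infty$ for some $\gamma\ne0$, and \eqref{mu} gives $n^2\gamma^2=1$.
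\end{proof}

\section{Differentials and growth}\label{growth}

Call a function $x$ \emph{admissible} if it is meromorphic on $\C$, has a simple zero at $0$, and satisfies
\begin{equation}\label{twist}
f(x)=f(z)y^2
\end{equation}
for some $y$ meromorphic on $\C$. By comparing the parities of the orders in \eqref{twist}, we see that $x$ does not vanish at any root of $f$. We attach to $x$ the non-zero function
\[ \sigma=\frac{f(z)\,x'^2}{f(x)}=\Bigl(\frac{x'}{y}\Bigr)^2, \]
which is the square of the ratio of $\de x/\sqrt{f(x)}$ to $\de z/\sqrt{f(z)}$. We write $N_1(r,x)$ for the contribution of the simple zeroes of $x$ to $N(r,1/x)$.

The next lemma says that $\sigma$ is much smaller than $x$, while $x$ has nearly as many simple zeroes as its size permits. The absence of poles of $x'/y$ was also used, for a cubic in place of $f$, in \cite{PV}.

\begin{lemma}\label{small}
Let $x$ be admissible. Then $\sigma$ is entire, and it is constant if $x$ is rational. With $L=\log r+\log T(r,x)$ we have nearly everywhere
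\[ T(r,\sigma)=O(L),\qquad T(r,x)\le N_1(r,x)+O(L). \]
\end{lemma}

\begin{proof}
A pole $p$ of $\sigma$ would be a pole of $x$ or a zero of $f(x)$. If $x$ has a pole of order $l$ at $p$, then $\ord_p\sigma\ge2l-2\ge0$. Suppose that $x-e$ has a zero of order $l\ge1$ at $p$, where $f(e)=0$. Then
\[ \ord_p\sigma=\ord_pf(z)+l-2 . \]
Here $\ord_pf(z)+l$ is positive, and it is even by \eqref{twist}. So $\sigma$ is entire.

If $x$ is rational then so is $y$. In the variable $t=1/z$ we have
\[ \sigma=t^4f(1/t)\,\frac{(\de x/\de t)^2}{f(x)}, \]
where $t^4f(1/t)$ is finite and non-zero at $t=0$, and $f(x)$ has even order there. The same calculation shows that $\sigma$ is finite at $\infty$, so it is constant.

In general, each factor on the right of
\[ \frac{x'^2}{f(x)}=\frac{x'}{1-x^2}\cdot\frac{x'}{1-4x^2} \]
is a linear combination of logarithmic derivatives $x'/(x-e)$. Hence Lemma~\ref{nev}(b) gives $T(r,\sigma)=m(r,\sigma)=O(L)$ nearly everywhere. By Lemma~\ref{nev}(a), or trivially if $\sigma$ is constant, the same bound holds for $m(r,1/\sigma)$ and $N(r,1/\sigma)$.

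Where $|x|\le\frac14$ we have $|f(x)|\ge\frac12$. So the identity
\[ \frac1{x^2}=\frac{f(z)}{\sigma f(x)}\Bigl(\frac{x'}x\Bigr)^2 \]
gives $m(r,1/x)=O(L)$ nearly everywhere. At a zero of $x$ of order $l\ge2$, the order of $\sigma$ is $2l-2\ge l$. Thus $N(r,1/x)\le N_1(r,x)+N(r,1/\sigma)$ for $r\geq 1$, and Lemma~\ref{nev}(a) finishes the proof.
\end{proof}

Let $c\ne0$ be a complex number. We say that $x$ is \emph{$c$-linked} to $\tilde x$ if $\tilde x/x$ takes the value $c$ at every simple zero of $x$. We first examine the case in which the two differentials are proportional.

\begin{lemma}\label{equal}
Let $x,\tilde x$ be admissible, with attached functions $\sigma,\tilde\sigma$. Suppose that $x$ is $c$-linked to $\tilde x$, that $\tilde\sigma=c^2\sigma$, and that $c\notin\Z$. Then $x'(0)$ and $\tilde x'(0)$ are integers.
\end{lemma}

\begin{proof}
Near $0$ write $x=S(q)$ and $\tilde x=S(\tilde q)$, with $q,\tilde q$ analytic and vanishing at $0$. Then $q'^2=\sigma/f(z)$ and $\tilde q'^2=\tilde\sigma/f(z)$. Also $\tilde q'(0)=cq'(0)\ne0$. Therefore $\tilde q=cq$.

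The function $s=x'/y$ is entire by Lemma~\ref{small}, and $q'=s/\sqrt{f(z)}$ for a suitable branch of the root. So $q$ continues analytically along every path avoiding the roots of $f$, and the identities
\begin{equation}\label{both}
x=S(q),\qquad \tilde x=S(cq)
\end{equation}
persist. As these roots lie in $|z|\le1$, we obtain an analytic function $g(\zeta)=q(e^\zeta)$ on the half-plane $\Re\zeta>0$.

Let $E$ be the set of $\lambda\in\Lambda$ with $c\lambda\notin\Lambda$. It contains some $\lambda_0$ by Lemma~\ref{mult}(a). For every $\lambda\in\Lambda$ it contains at least one of $\lambda,\lambda+\lambda_0$. So there is $\varrho_0$ such that every disc of radius $\varrho_0$ meets $E$.

If $g(\zeta)\in E$ and $g'(\zeta)\ne0$, then by \eqref{both} the point $e^\zeta$ is a simple zero of $x$ but not a zero of $\tilde x$. This contradicts the link. Hence $g$ maps no domain univalently onto a disc of radius $\varrho_0$, and Lemma~\ref{bloch} gives $b|g'(\zeta)|\Re\zeta\le\varrho_0$. In other words $|zq'(z)|=O(1/\log|z|)$, and so
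\[ |s|=|q'|\,|f(z)|^{1/2}=o(|z|). \]
Thus $s$ is constant, and $\sigma=a^2$ with $a=x'(0)$.

Now substitute $z=S(w)$ near $w=0$. We find $\de q/\de w=a$, so that
\[ x(S(w))=S(aw),\qquad \tilde x(S(w))=S(caw). \]
These identities extend to the complement of the poles of $S$, and their left-hand sides are periodic with respect to $\Omega$. So $a\Omega$ and $ca\Omega$ lie in $\Omega$. By Lemma~\ref{mult}(a), both $a$ and $ca=\tilde x'(0)$ are integers.
\end{proof}

We can now prove the main lemma.

\begin{lemma}\label{chain}
Let $k\ge0$ and let $c\ne0$ be a complex number. Let $x_0=z,x_1,\ldots,x_{k+2}$ be admissible, with $x_j$ $c$-linked to $x_{j+1}$ for $j=0,\ldots,k+1$. If $x_{k+2}$ lies in $\cM_k$, then $c$ is an integer.
\end{lemma}

\begin{proof}
Assume that $c\notin\Z$, and let $\sigma_j$ be attached to $x_j$. The links at $0$ give $x_j'(0)=c^j$. We claim that
\begin{equation}\label{nonzero}
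\sigma_{j+1}-c^2\sigma_j\ne0\qquad(j=0,\ldots,k+1).
\end{equation}
Otherwise $c^j$ and $c^{j+1}$ would be integers by Lemma~\ref{equal}. Then $c$ would be both rational and an algebraic integer, contrary to our assumption.

At a simple zero $p$ of $x_j$ we have $x_{j+1}(p)=0$ and $x_{j+1}'(p)=cx_j'(p)$. So the function in \eqref{nonzero} vanishes at $p$, and therefore
\[ N_1(r,x_j)\le T(r,\sigma_j)+T(r,\sigma_{j+1})+O(1). \]
By Lemma~\ref{small} we get, nearly everywhere,
\[ T(r,x_j)=O\bigl(\log r+\log T(r,x_j)+\log T(r,x_{j+1})\bigr). \]
Since $T(r,x_j)\to\infty$ the middle term can be absorbed on the left, leaving
\begin{equation}\label{step}
T(r,x_j)=O\bigl(\log r+\log T(r,x_{j+1})\bigr).
\end{equation}

We start from $T(r,x_{k+2})=O(\exp_k(r))$ and apply \eqref{step} $k$ times, obtaining $T(r,x_2)=O(r)$ nearly everywhere. One more application gives $T(r,x_1)=O(\log r)$ nearly everywhere. So $x_1$ is rational by Lemma~\ref{nev}(c), and $\sigma_1$ is constant by Lemma~\ref{small}. Its value at $0$ is $c^2$, while $\sigma_0=1$. This contradicts \eqref{nonzero} for $j=0$.
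\end{proof}

\section{Proof of Theorem~\ref{thm1}}\label{proof1}

It suffices to find a system defining a set $Z$ of integers that contains all the odd integers. For then we can adjoin a new distinguished unknown $\nu$ and the equation
\begin{equation}\label{parity}
(\nu-c)(\nu-c-1)=0,
\end{equation}
where $c$ ranges over $Z$, and this defines $\Z$.

Put $a_0=z$ and $b_0=1$. Our system consists of
\begin{equation}\label{r0}
c(c-2)d=1
\end{equation}
together with, for $j=1,\ldots,k+2$,
\begin{align}
a_j\alpha_j+b_j\beta_j&=1,\label{r1}\\
(b_j^2-a_j^2)(b_j^2-4a_j^2)&=f(z)y_j^2,\label{r2}\\
a_jb_{j-1}-ca_{j-1}b_j&=a_{j-1}^2w_j.\label{r3}
\end{align}

Take a solution in $R$. By \eqref{r0} the entire function $c$ omits $0$ and $2$, so it is a non-zero constant by Picard's Theorem.

We show by induction that $b_j\ne0$, that $x_j=a_j/b_j$ is admissible, and that $x_{j-1}$ is $c$-linked to $x_j$. Let $p$ be a simple zero of $x_{j-1}$. By \eqref{r1} for $j-1$, or directly if $j=1$, it is a simple zero of $a_{j-1}$ and $b_{j-1}(p)\ne0$. Then \eqref{r3} gives $a_j(p)=0$, and \eqref{r1} gives $b_j(p)\ne0$. Dividing \eqref{r3} by $a_{j-1}b_j$ we get
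\[ \frac{x_j}{x_{j-1}}-c=\frac{a_{j-1}w_j}{b_j}, \]
which vanishes at $p$. This is the link. Taking $p=0$ shows that $b_j\ne0$ and that $x_j$ has a simple zero at $0$. Finally \eqref{r2} gives \eqref{twist}, which completes the induction. As $x_{k+2}\in\cM_k$, Lemma~\ref{chain} shows that $c\in\Z$.

Conversely let $c=n$ be an odd integer. We solve the system in $\Q[z]$. Equation \eqref{r0} determines $d\in\Q$. Write $x_j=\mu_{n^j}(z)=a_j/b_j$ with $a_j,b_j$ coprime in $\Q[z]$, so that \eqref{r1} is solvable. By \eqref{mu}, equation \eqref{r2} holds with
\[ y_j=n^{-j}(a_j'b_j-a_jb_j'). \]
Since $x_j=\mu_n(x_{j-1})$, the function $(x_j-nx_{j-1})/x_{j-1}^2$ is finite at every zero of $a_{j-1}$. Hence $a_{j-1}^2$ divides the polynomial $b_jb_{j-1}(x_j-nx_{j-1})$, which gives \eqref{r3}. This proves Theorem~\ref{thm1}.

\section{Zeroes and curves of genus one}\label{genus}

In a field we need a substitute for \eqref{r1} and \eqref{r3}. It is provided by
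\begin{equation}\label{V}
v^2=A^2u^2+Ah^2(u^4+A^2).
\end{equation}

\begin{lemma}\label{local}
Let $A\ne0,h,u,v$ be meromorphic on $\C$ and satisfy \eqref{V}. Then $h$ vanishes at every point where $A$ has odd order.
\end{lemma}

\begin{proof}
Suppose that $a=\ord_pA$ is odd and $\ord_ph\le0$. Put $l=\ord_pu$, which may be infinite. As $4l\ne2a$, the order of $u^4+A^2$ is $\min\{4l,2a\}$, which is even and less than $2l+a$. So the order of $Ah^2(u^4+A^2)$ is odd and less than $2l+2a=\ord_p(A^2u^2)$. Then $v^2$ has odd order, which is impossible.
\end{proof}

We need the converse only for rational $A$ and $h$.

\begin{lemma}\label{global}
Let $A\ne0$ and $h$ be in $\C(z)$. Suppose that $h$ vanishes at every point of $\C$ where $A$ has odd order, and that $h(\infty)$ is finite and non-zero with $4h(\infty)^4\ne1$. Then \eqref{V} has a solution $u,v$ in $\cM_\fin$.
\end{lemma}

\begin{proof}
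The equation is preserved by $(A,u,v)\mapsto(Ag^2,ug,vg^3)$ for $g\ne0$ in $\C(z)$, so we may suppose that $A$ is a squarefree polynomial. If it is constant we take $u=0$. Otherwise let $p_1,\ldots,p_d$ be its zeroes. Write $h=h_1/h_2$ with coprime polynomials $h_1,h_2$. Then $A$ divides $h_1$, and $h_2(p_j)\ne0$ for each $j$. On replacing $v$ by $v/h_2$ we have to solve
\begin{equation}\label{P}
v^2=P(z,u),\qquad P(z,u)=A^2h_2^2u^2+Ah_1^2(u^4+A^2).
\end{equation}

\smallskip
\emph{The flow.} The polynomial
\[ B=Ah_1(h_2^4-4h_1^4) \]
is non-zero, of degree at least $2$. Where $B(z)\ne0$, the quartic $P(z,\cdot)$ has distinct roots, and the completions of the curves \eqref{P} form a smooth family of compact curves of genus one. The vector field
\[ v\frac{\partial}{\partial u}+\frac12\frac{\partial P}{\partial u}\frac{\partial}{\partial v} \]
is dual to $\de u/v$, so it is holomorphic without zeroes on each of these curves. Write $Q\oplus t$ for the point reached from $Q$ after flowing for time $t\in\C$. This is holomorphic in $(z,Q,t)$ as long as $B(z)\ne0$.

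The vector field is also polynomial in $z,u,v$. So the local existence theorem for differential equations gives the following, even at a zero $p$ of $B$.

\begin{itemize}
\item[$(*)$] If $Q(z)$ is an analytic solution of \eqref{P} near $p$ with values in $\C^2$, and $t(z)$ is analytic near $p$ with $t(p)=0$, then $Q(z)\oplus t(z)$ is another such solution.
\end{itemize}

\smallskip
\emph{Two algebraic solutions.} The equation \eqref{P} is satisfied by
\[ Q^-=\bigl(0,\ h_1A\sqrt A\bigr),\qquad Q^+=\bigl(1,\ A\sqrt D\bigr), \]
where $D=h_2^2+(1+A^2)h_1^2/A$ is a polynomial not vanishing at any $p_j$.

Choose a direction not parallel to any line through two distinct zeroes of $BD$, and let $\ell_j$ be the closed ray from $p_j$ in that direction. Let $U_j(\varrho)$ be the open $\varrho$-neighbourhood of $\ell_j$. Fix $\delta>0$ so small that the convex sets $U_j(6\delta)$ are disjoint and contain no zeroes of $BD$ apart from the $p_j$. Then $Q^-$ has an analytic branch on the complement of the rays, and $Q^+$ has one on each $U_j(6\delta)$. We fix these branches.

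The domain $W_j=U_j(6\delta)\setminus\ell_j$ is simply connected and free of zeroes of $B$. So the elliptic integral of $\de u/v$ from $Q^+$ to $Q^-$ has an analytic branch $t_j$ on $W_j$, and
\begin{equation}\label{jump}
Q^+\oplus t_j=Q^-\qquad\text{on }W_j .
\end{equation}

To study $t_j$ for large $z$, substitute $u=\sqrt A\,X$ and $v=h_1A\sqrt A\,Y$. Then \eqref{P} becomes
\begin{equation}\label{jac}
Y^2=X^4+\kappa X^2+1,\qquad\kappa=h^{-2},
\end{equation}
with $\de X/Y=Ah_1\,\de u/v$. By hypothesis $\kappa$ is analytic at $\infty$ with $\kappa(\infty)\ne\pm2$, so the family \eqref{jac} is smooth there. The point $Q^-$ becomes $(0,1)$, and $Q^+$ has $X=1/\sqrt A$. Both are analytic functions of $z^{-1/2}$ on a disc about $0$, and so is every branch of the integral of $\de X/Y$ between them.

Far out, $W_j$ consists of two half-strips, and on each of them $Ah_1t_j$ agrees with one such branch. Therefore $Ah_1t_j$, and with it $t_j$, is bounded there. They remain bounded when continued across the far part of $\ell_j$ from either side.

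\smallskip
\emph{Gluing.} For $\varrho=\delta$ and $\varrho=5\delta$ put
\[ I_\varrho(z)=\frac{B(z)}{2\pi i}\sum_{j=1}^d\int_{\partial U_j(\varrho)}\frac{t_j(\zeta)}{B(\zeta)}\,\frac{\de\zeta}{\zeta-z}, \]
with positively oriented contours. On these contours $t_j/B$ is $O(|\zeta|^{-2})$, so it is absolutely integrable. Let $U^+$ be the set of points at distance less than $4\delta$ from the union of the rays, and $U^-$ the set at distance more than $2\delta$. Define $t^+=I_{5\delta}$ on $U^+$ and $t^-=I_\delta$ on $U^-$. In both cases $|\zeta-z|\ge\delta$ on the contours. So $t^\pm$ is analytic on $U^\pm$, and
\begin{equation}\label{bound}
|t^\pm(z)|\le C|B(z)|
\end{equation}
there, for some constant $C$.

Cauchy's formula for the regions between the contours gives $t^+-t^-=t_j$ on $U^+\cap U^-\cap W_j$. By \eqref{jump} it follows that
\[ Q^+\oplus t^+=Q^-\oplus t^-\qquad\text{on }U^+\cap U^- . \]
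So the two sides together define a holomorphic section of our family away from the zeroes of $B$. By \eqref{bound} and $(*)$, its coordinates $u,v$ extend analytically across those zeroes. In particular they are not identically infinite. Thus $u,v$ are meromorphic on $\C$ and satisfy \eqref{P}.

\smallskip
\emph{Growth.} Let $G(\kappa,\tau)$ be the $X$-coordinate of the point of \eqref{jac} reached from $(0,1)$ by flowing for time $\tau$ along the vector field dual to $\de X/Y$. For $\kappa$ near $\kappa(\infty)$ and all $\tau$, this is a holomorphic map to the Riemann sphere. It has independent periods $\omega_1(\kappa),\omega_2(\kappa)$, analytic in $\kappa$, so that
\[ G\bigl(\kappa,\tau+n_1\omega_1(\kappa)+n_2\omega_2(\kappa)\bigr)=G(\kappa,\tau)\qquad(n_1,n_2\in\Z). \]
Restrict $\kappa$ to a small closed disc about $\kappa(\infty)$. By compactness, both partial derivatives of $G$ are bounded in the spherical metric for $\tau$ in a period parallelogram. Differentiating the last identity shows that, for all $\tau$ and in the same metric,
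\begin{equation}\label{partials}
\|\partial G/\partial\tau\|=O(1),\qquad\|\partial G/\partial\kappa\|=O(1+|\tau|).
\end{equation}

Every point is the centre of an open disc of radius $\delta$ contained in $U^-$ or in $U^+$. If the point is far enough out, then on that disc
\[ X=u/\sqrt A=G(\kappa(z),\tau(z)), \]
with $\tau=Ah_1t^-$ or $\tau=Ah_1(t^+-t_j)$ respectively. In the second case we continue $\sqrt A$ and $t_j$ together across $\ell_j$ if necessary. By \eqref{bound}, $\tau$ is bounded by a fixed power of $|z|$ on the disc. By Cauchy's estimate so is $\tau'$ at the centre.

Now \eqref{partials} bounds the spherical derivative of $X$ by a power of $|z|$. Squaring is a Lipschitz map of the sphere, so the same holds for the single-valued function $X^2=u^2/A$. By Lemma~\ref{nev}(d) this function has finite order. Hence so has $u$, and then so has $v$ by \eqref{P}.
\end{proof}

\section{Proof of Theorem~\ref{thm2}}\label{proof2}

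By \eqref{parity} it again suffices to define a set of integers containing all the odd ones. Put $x_0=z$. The system is
\begin{equation}\label{f0}
cd=1,\qquad e^2=1+c^6
\end{equation}
together with, for $j=0,\ldots,k+1$,
\begin{align}
f(x_{j+1})&=f(z)y_{j+1}^2,\label{f1}\\
h_jx_j(1-x_j)&=(1-z)(x_{j+1}-cx_j),\label{f2}\\
v_j^2&=x_j^2u_j^2+x_jh_j^2(u_j^4+x_j^2).\label{f3}
\end{align}

Take a solution in $R$. The pair $(c,e)$ gives a holomorphic map from $\C$ to a compact Riemann surface of genus two. Such a map lifts to the unit disc, so it is constant. Thus $c$ is a non-zero constant.

Suppose inductively that $x_j$ is admissible, and let $p$ be a simple zero of $x_j$. Then $p\ne1$, because $1$ is a root of $f$. By \eqref{f3} and Lemma~\ref{local} we have $h_j(p)=0$. So by \eqref{f2} the function
\[ \frac{x_{j+1}}{x_j}-c=\frac{h_j(1-x_j)}{1-z} \]
vanishes at $p$. Hence $x_j$ is $c$-linked to $x_{j+1}$. In particular $x_{j+1}$ has a simple zero at $0$, and by \eqref{f1} it is admissible. Now Lemma~\ref{chain} gives $c\in\Z$.

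Conversely let $c=n$ be an odd integer. We solve the system in $\cM_\fin$. The equations \eqref{f0} have constant solutions. Take $x_j=\mu_{n^j}(z)$, so that \eqref{f1} is solvable by \eqref{mu}. Then \eqref{f2} holds with the rational function
\[ h_j=\frac{1-z}{1-x_j}\Bigl(\frac{\mu_n(x_j)}{x_j}-n\Bigr). \]
If $n=\pm1$ then $h_j=0$, and we take $u_j=v_j=0$.

Otherwise we use Lemma~\ref{mult}(b). At a zero of $x_j$ in $\C$, the first factor of $h_j$ is finite and the second vanishes. At a pole of $x_j$ in $\C$, the first vanishes and the second is finite. Also
\[ h_j(\infty)=\pm n^j\Bigl(\pm\frac1n-n\Bigr) \]
is a non-zero rational number, so $4h_j(\infty)^4\ne1$. Thus Lemma~\ref{global} applies with $A=x_j$ and $h=h_j$, and it provides $u_j,v_j$ in $\cM_\fin$ satisfying \eqref{f3}. This proves Theorem~\ref{thm2}.

\section{Examples}\label{examples}

With $k=1$, Theorem~\ref{thm1} applies to the ring of entire solutions of linear differential equations over $\C[z]$, to the ring of Siegel's $E$-functions, and to the ring of entire functions of finite order with rational Taylor coefficients. For general $k$ it applies to the ring of functions built from $\C[z]$ by ring operations and exponentials nested at most $k$ deep. With $k=2$ the two theorems cover the entire and the meromorphic functions of finite hyper-order, meaning those for which $\log T(r,x)$ is bounded by a power of $r$.

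Finally we show that some restriction on growth is needed in Lemma~\ref{chain}.

\begin{example}\label{ex}
For every admissible $x$ and every complex $c\ne0$, there is an admissible $\tilde x$ such that $x$ is $c$-linked to $\tilde x$.
\end{example}

To see this, write locally $x=S(q)$ with $S'(q)=y\sqrt{f(z)}$. Then $q'=s/\sqrt{f(z)}$ for the entire function $s=x'/y$. By interpolation there is an entire $g$ with
\[ g(p)=0,\qquad f(p)g'(p)=(c-1)s(p) \]
at every simple zero $p$ of $x$. Put $\tilde q=q+g\sqrt{f(z)}$ and $\tilde x=S(\tilde q)$. As $S$ is odd, the addition theorem
\[ S(w_1+w_2)=\frac{S(w_1)S'(w_2)+S'(w_1)S(w_2)}{1-4S(w_1)^2S(w_2)^2} \]
shows that $\tilde x$ is single-valued and meromorphic on $\C$. At each $p$ we have $\tilde q=q$ and $\tilde q'=cq'$, which gives the link. Further $\tilde s=\tilde q'\sqrt{f(z)}=s+fg'+\frac12f'g$ is entire and non-zero, and $f(\tilde x)=f(z)(\tilde x'/\tilde s)^2$. So $\tilde x$ is admissible.

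Thus there is an infinite chain $z=x_0,x_1,x_2,\ldots$ with $c=\frac12$, say. By Lemma~\ref{chain}, in any such chain $x_{k+2}$ lies outside $\cM_k$ for every $k$.

\end{document}
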